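\documentclass[leqno,12pt]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\WW{\mathbb W}
\newcommand\HH{\mathbf H}
\newcommand\ee{\mathbf e}
\newcommand\one{\mathbf 1}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cT{\mathcal T}
\newcommand\sS{\mathsf S}
\newcommand\sL{\mathsf L}
\newcommand\sP{\mathsf P}
\newcommand\fm{\mathfrak m}
\newcommand\fd{\mathfrak d}
\newcommand\eps{\varepsilon}
\newcommand\Op{\operatorname{Op}}

\begin{document}

\title[Riesz means on complex spheres]{The critical index for Riesz means of the sublaplacian on complex spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $p$, the critical index for the $L^p$-summability of the Riesz means of the sublaplacian on $S^3$. With $\gamma=|\frac1p-\frac12|$, it equals $\max\{0,\frac53\gamma-\frac16,3\gamma-\frac12\}$.

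On the complex sphere of dimension $d\ge5$ we show that the index equals $d\gamma-\frac12$ when $\gamma\ge2/(3d-2)$, and that its largest excess over the Euclidean index lies between $1/(3d)$ and $1/(2d)$. These results improve the bound $d\gamma$ of Casarino and Peloso.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

This paper concerns the order of Riesz summation needed to recover an $L^p$ function on a complex sphere from its expansion in eigenfunctions of the sublaplacian.

Let $n\ge2$ and $d=2n-1$. The space $L^2(S^{2n-1})$ is the orthogonal sum of the spaces $\mathcal H^{\ell,\ell'}$ of spherical harmonics of bidegree $(\ell,\ell')$. The sublaplacian $\cL$ acts on $\mathcal H^{\ell,\ell'}$ as multiplication by $2\ell\ell'+(n-1)(\ell+\ell')$, and its Riesz means are
$$S_R^\delta=(1-\cL/R)_+^\delta .$$
The \emph{critical index} $\delta_c(p)$ is the infimum of the $\delta\ge0$ for which these operators are bounded on $L^p$ uniformly in $R$. For $p<\infty$, uniform boundedness is equivalent to the norm convergence $S_R^\delta f\to f$ for all $f\in L^p$. We always write $\gamma=|\frac1p-\frac12|$.

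Alexopoulos and Lohou\'e \cite{AL} obtained $\delta_c(p)\le(d+1)\gamma$, and Casarino and Peloso \cite{CP} proved $\delta_c(p)\le d\gamma$. The multiplier theorem of Cowling, Klima and Sikora \cite{CKS} gives $\delta_c(p)\le(d-1)\gamma$ by interpolation. We know of no better published bound on the sphere.

The closest work concerns the Heisenberg group of dimension $d$. There M\"uller, Niedorf, Seeger and Stovall \cite{MNSS} recently proved that $\delta>d\gamma-\frac12$ suffices when $\gamma\ge3/(2d+2)$. By a result of Martini, quoted in \cite{MNSS}, this index cannot be lowered.

Our first theorem settles the problem on $S^3$.

\begin{theorem}\label{thm3}
If $n=2$ and $1\le p\le\infty$, then
$$\delta_c(p)=\max\Bigl\{0,\ \frac53\gamma-\frac16,\ 3\gamma-\frac12\Bigr\}.$$
In particular, the Riesz means of all positive orders converge in $L^p(S^3)$ if and only if $5/3\le p\le5/2$.
\end{theorem}

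\begin{theorem}\label{thmn}
Let $n\ge3$ and $1\le p\le\infty$.
\begin{itemize}
\item[(a)] If $\gamma\ge2/(3d-2)$, then $\delta_c(p)=d\gamma-\frac12$. For smaller $\gamma$ we have $\delta_c(p)\le(d+2)\gamma/4$.
\item[(b)] If $\gamma\le1/(2d)$, then $\delta_c(p)\le\gamma$. For every $p$,
$$0\le\delta_c(p)-\max\{0,d\gamma-\tfrac12\}\le\frac1{2d},$$
and this difference is at least $1/(3d)$ when $\gamma=1/(2d)$.
\end{itemize}
\end{theorem}

The range in (a) is larger than the Stein--Tomas range $\gamma\ge1/(d+1)$. The upper bounds in (b) use the recent solution of the Euclidean local smoothing conjecture \cite{O}; nothing else in the paper depends on it. For $n\ge3$ and $0<\gamma<2/(3d-2)$ we do not obtain the exact index.

The proofs run as follows. In Section 2 we transfer the planar Bochner--Riesz theorem, in the manner of Coifman and Weiss, to a phase space norm on the sphere. This disposes of long times and leaves an evolution equation on a unit time interval. For $n=2$ its trajectories behave like jets of cubic polynomials. In Section 3 we prove a sharp entropy inequality for these trajectories and use it in an induction on scales. Section 4 treats higher dimensions, and Section 5 contains the lower bounds.

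Several ideas are borrowed. Our norm is a relative of the wave envelope norm of Guth, Wang and Zhang \cite{GWZ} and of the wave packet density of \cite{GHLW}. Lipschitz branching functions are familiar from projection theory, see \cite{OS}, and the use of conditionally independent copies goes back to Katz and Tao \cite{KT}. Lemma \ref{kakeya} is a quantitative counterpart of a case of the projection theorem of Gan, Guo and Wang \cite{GGW}. The proof of Theorem \ref{thmn}(a) follows the scheme of Wang and Wu \cite{WW}, also used in \cite{GHLW}, which combines refined decoupling \cite{GIOW} with a two-ends argument.

Unless stated otherwise, $X\lessapprox Y$ means $X\le C_\epsilon h^{-\epsilon}Y$ for every $\epsilon>0$, where $h$ is the semiclassical parameter. An error is \emph{negligible} if it is $O(h^M)$ times the norm of the data for every $M$. By duality we take $p\ge2$, and we put $r=p/2$.

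\section{Preliminaries}

\subsubsection*{Dyadic pieces}
For $F$ supported in a fixed compact set and $s>d/2$, one has, uniformly in $R$,
\begin{equation}\label{cks}
\|F(\cL/R)\|_{1\to1}\lesssim\|F\|_{H^s};
\end{equation}
see \cite{CKS} and \cite[Remark 4.1]{BMSV}. For $\varphi\in C_c^\infty(\frac12,2)$ and $0<\eps\le\frac14$ put
$$E=\cL/R,\qquad T=\varphi\bigl((1-E)/\eps\bigr).$$
We may assume $R\ge1$, since otherwise $T=0$. Let $\alpha(p)$ be the infimum of the $\alpha\ge0$ such that $\sup_R\|T\|_{p\to p}\le C_\varphi\eps^{-\alpha}$ for all $\varphi$. A dyadic decomposition of $(1-E)_+^\delta$ gives $\delta_c(p)\le\alpha(p)$. The function $\alpha$ is convex in $1/p$, with $\alpha(2)=0$, and $\alpha(\infty)\le(d-1)/2$ by \eqref{cks}. All our upper bounds therefore follow from
\begin{align}
&\alpha(\tfrac52)=0,\qquad\alpha(4)\le\tfrac14&&(n=2),\label{goal3}\\
&\alpha(p)\le d\gamma-\tfrac12\quad\text{for }p=2+\tfrac8{3(d-2)}&&(n\ge3),\label{goala}\\
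&\alpha(p)\le\gamma\quad\text{for }p=\tfrac{2d}{d-1}&&(n\ge3).\label{goalb}
\end{align}

\subsubsection*{Wave packets}
Fix a real $\phi\in C_c^\infty((-\pi,\pi)^m)$ with $\sum_{j\in\ZZ^m}\phi(x-j)^2=(2\pi)^{-m}$. The functions
$$\phi_w(x)=h^{-m/4}\phi\bigl((x-x_w)/\sqrt h\bigr)e^{i\xi_w\cdot x/h},\qquad w=(x_w,\xi_w)\in\sqrt h\,\ZZ^{2m},$$
form a Parseval frame of $L^2(\RR^m)$. For a sequence $c=(c_w)$ let $\|c\|_B$ be its $\ell^2$ norm over the set $B$, and define
\begin{equation}\label{norm}
[c]^p=\sum_B\rho_B^{-m(r-1)}\|c\|_B^p .
\end{equation}
The sum is over the dyadic cubes $B\subset\RR^{2m}$ of side $\rho_B=2^j\sqrt h$, $j\ge0$. We write $[f]$ for the norm of the frame coefficients of $f$. If $f$ is supported in a fixed bounded set, the inequalities of Bessel and H\"older, applied to the cubes lying over a given spatial cube, give
\begin{equation}\label{bessel}
[f]\lessapprox\|f\|_p .
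\end{equation}

We use the Weyl quantization $\Op_h$, and the following theorem of Tataru and Koch--Tataru; see \cite[Theorem 1]{MMT}.

\begin{lemma}\label{packets}
Let $h=1$, and let $H(t,X)$ be real, with bounded $X$-derivatives of all orders $\ge2$. For $|t|\le1$ its Hamilton flow $w\mapsto X_w(t)=(x_w(t),\xi_w(t))$ is uniformly bi-Lipschitz. The solution of $(D_t+\Op_1H)\psi_w=0$ with $\psi_w(0)=\phi_w$ is
$$\psi_w=e^{i\Theta_w}a_w(t,x-x_w(t)),\qquad\Theta_w=\xi_w(t)\cdot(x-x_w(t))+\int_0^t(\xi_w\cdot\dot x_w-H),$$
and each Schwartz seminorm of $a_w(t)$ is bounded in terms of finitely many of these derivatives.
\end{lemma}

The passage from $\psi_w$ to $a_w$ is a moving phase space translation. It replaces $H$ by its second order Taylor remainder at $X_w(t)$. We call this \emph{centring} the equation on the trajectory.

For the equation $(hD_t+\Op_hH)\psi=0$ on an interval $I=[t_I,t_I+\tau)$, $h\le\tau\le1$, we put $P=(\tau/h)^{1/2}$ and measure time in units $\tau$ and space in units $\tau/P$. This gives an equation with $h=1$ and Hamiltonian
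\begin{equation}\label{HI}
H_I=P^2H(t_I+\tau t,\tau x/P,\xi/P),
\end{equation}
to which Lemma \ref{packets} applies.

We shall often use the following \emph{transport principle}. Suppose that a matrix is bounded on $\ell^2$ and decays rapidly, at a scale $\rho_0\ge\sqrt h$, away from the graph of a bi-Lipschitz map. Up to a negligible error, its output in a cube of side $\rho\ge\rho_0$ depends on its input in $\lessapprox1$ cubes of the same side. Hence it increases the part of \eqref{norm} with $\rho_B\ge\rho_0$ by a factor $\lessapprox1$.

\subsubsection*{Reduction to an evolution equation}
Let $x=(\theta,y)\in\RR\times\RR^{d-2}$, with dual variables $\xi=(\mu,\eta)$. We consider two classes of real Hamiltonians.
\begin{itemize}
\item[(A)] $H(t,x,\xi)-\frac12|\eta|^2$ is bounded with all its derivatives, and $\partial_\eta^2H\ge\frac12$.
\item[(B)] $d=3$ and $H=y\mu+\frac12\eta^2+ay^2+\varrho(y,\eta)$, where $0\le a\le2$, the function $\varrho$ is bounded with all its derivatives, and $|\nabla^2\varrho|\le\beta$.
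\end{itemize}
The estimate to be proved is
\begin{equation}\label{local}
\Bigl\|\sum c_w\psi_w\Bigr\|_{L^p([0,1]\times\RR^{d-1})}\le Ch^{-\alpha-\epsilon}[c]
\end{equation}
for $c$ supported in a bounded set. Here $C$ may depend on $\epsilon$, on that set and on the bounds for $H$.

\begin{proposition}\label{reduction}
Let $2<p\le4$ and $\alpha\ge0$. Suppose that for every $\epsilon>0$ the estimate \eqref{local} holds in the class {\rm(A)}, or that $n=2$ and it holds in the class {\rm(B)} for some $\beta=\beta(\epsilon)>0$. Then $\alpha(p)\le\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1: rescaling.} Let $A$ and $D$ act on $\mathcal H^{\ell,\ell'}$ by $\ell+\ell'+n-1$ and $\ell-\ell'$. Then $D$ generates the rotations $z\mapsto e^{i\theta}z$, and $2\cL=A^2-D^2-(n-1)^2$.

Put $K=\eps^{-\epsilon}$ and $h_0=\max\{\eps/K,(2R)^{-1/2}\}$. Decomposing dyadically in $D$, we write $T$ as a sum of $O(\log(1/\eps))$ operators
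$$T_h=T\chi(E,\mu),\qquad\mu=D/(2Rh),\qquad h=2^jh_0\lesssim1 .$$
The smooth cutoff $\chi$ is supported where $E\sim1$ and $|\mu|\le2$, and also $|\mu|\ge\frac12$ if $h>h_0$. In the latter case we may assume $\mu>0$, by complex conjugation.

Let $\kappa=(2Rh^2)^{-1/2}\le1$. Multiply horizontal lengths on the sphere by $\kappa^{-1}$, and lengths along the Hopf fibres by $\kappa^{-2}$. The resulting metrics $g$ have uniformly bounded geometry and polynomial volume growth. Moreover $E+\mu^2=-h^2\Delta_g$, and $\mu$ is $h/i$ times a unit Killing field.

By the functional calculus \cite[Chapter 8]{DS}, $C_c^\infty$ functions of $(E,\mu)$ are $h$-pseudodifferential operators, uniformly in $\kappa$. The negligible remainders here and below have kernels that decay rapidly with the distance, by finite propagation speed for $\Delta_g$, so they can be summed over unit balls.

Define $[f]^p$ on the sphere by summing over a uniform atlas, with a partition of unity. Then \eqref{bessel} still holds. For real $J\in C_c^\infty(\RR^2)$ and bounded $s$, Lemma \ref{packets}, used in finitely many successive charts, and the transport principle show that
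\begin{equation}\label{fio}
e^{isJ(E,\mu)/h}\chi(E,\mu)\text{ has norm }\lessapprox1\text{ for }[\,\cdot\,],\text{ and }\lesssim h^{-C}\text{ on }L^p .
\end{equation}
The same holds for $e^{i\theta D}\chi(E,\mu)$ and all $\theta$, since $e^{i\theta D}$ comes from an isometry.

\emph{Step 2: long times.} We claim that
\begin{equation}\label{long}
[T_hf]\lesssim K\|f\|_p,\qquad\|T_hf\|_p\lesssim Kh^{-C}\|f\|_p .
\end{equation}
If $h=\eps/K$, write $2\pi T_h=\int K\hat\varphi(Ks)e^{is(1-E)/h}\chi\,ds$. The range $|s|\ge1$ is negligible, and \eqref{fio} applies to the rest.

Otherwise $\mu\sim1$ or $\kappa=1$. Put $\xi_1=h(A-D)$ and $\xi_2=(A+D)/(2Rh)$, so that
\begin{equation}\label{xi}
\xi_1\xi_2=E+(n-1)^2/(2R),\qquad\xi_2=\kappa^2\xi_1+2\mu .
\end{equation}
Near the support of $\chi$ we have $\xi_1\sim\xi_2\sim1$, and $\xi_1$ is a uniformly smooth function of $(E,\mu)$. Thus \eqref{fio} applies to the whole torus action $W(s,\theta)=e^{is(A-D)+i\theta D}$.

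The operator $T$ acts on the function $(s,\theta)\mapsto W(s,\theta)\chi f$ as a Fourier multiplier. After a linear change of variables, its symbol is a bump on the $\eps$-neighbourhood of a compact arc of a hyperbola. By the Carleson--Sj\"olin theorem \cite{Sj}, its norm on $L^p(\RR^2)$ is $O(\eps^{-\epsilon'})$ for every $\epsilon'>0$, since $p\le4$. By the theorems of de Leeuw and Marcinkiewicz--Zygmund, the same bound holds on the torus for Hilbert space valued functions. Apply it to the vector of frame coefficients in each cube $B$, and sum over $B$:
$$[T_hf]^p\lessapprox\iint[WT\chi f]^p\,ds\,d\theta\lesssim\eps^{-p\epsilon'}\iint[W\chi f]^p\,ds\,d\theta\lessapprox\eps^{-p\epsilon'}\|f\|_p^p .$$
The same argument with point values in place of frame coefficients gives the second bound in \eqref{long}.

\emph{Step 3: the local equation.} Put $u_j=((E-1)/h)^jT_hf$. This is $(\eps/h)^j$ times a function of the same form as $u_0$, and $\eps/h\le K$. Hence $[u_j]\lesssim K^{j+1}\|f\|_p$. For small $\epsilon$ we have $\eps\le\sqrt h$, so \eqref{long} also shows that the frame coefficients of $u_j$ are negligible unless they lie within $\lessapprox\sqrt h$ of the set where the symbol of $E$ equals $1$.

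Cover the part of this set where $\mu$ is bounded by small, boundedly overlapping microlocal cutoffs $\Psi$. For each $\Psi$ choose coordinates $(t,y)$ on the base of the Hopf fibration and $\theta$ on the fibre, such that the symbol of $E$ at the origin is $\zeta^2+|\eta|^2$ and $\Psi$ lives near $(\zeta,\eta)=(1,0)$. Here $\zeta$ is dual to $t$. The symbol of $E-1$ is then an elliptic multiple of $\zeta+H$, where $H=-1+\frac12|\eta|^2+O(|\eta|^4+|t|+|y|)$. Cutting off the error term, we extend $H$ to a member of (A).

For $n=2$ we use unitary invariance and the coordinates
$$z=\Bigl(\sqrt{\tfrac12-\kappa y}\,e^{i(2\kappa^2\theta+\kappa t)},\ \sqrt{\tfrac12+\kappa y}\,e^{i(2\kappa^2\theta-\kappa t)}\Bigr).$$
With $\mu$ now dual to $\theta$ and $b=1-4\kappa^2y^2$, the symbol of $E$ is $b\eta^2+(\zeta+y\mu)^2/b$. So $H=y\mu-\sqrt{b(1-b\eta^2)}$. Up to an irrelevant constant, this agrees near $y=\eta=0$ with a member of (B), for any prescribed $\beta$.

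Let $\cP=D_t+h^{-1}\Op_hH$ and $\psi=\Psi u_0$. By the symbol calculus, $\cP^2\psi=\sum_{j\le2}\Psi_ju_j$ up to a negligible error, where the $\Psi_j$ have order zero and the microsupport of $\Psi$. Hence $\sum_\Psi[\cP^2\psi]^p\lessapprox K^{3p}\|f\|_p^p$, the norm being taken in $d$ variables.

By Duhamel's formula, the map $\cP^2\psi\mapsto\cP\psi(t)$ is bounded from $L^2(\RR^d)$ to $L^2(\RR^{d-1})$. By Lemma \ref{packets} and the concentration near $\{E=1\}$, the coefficients of $\cP\psi(t)$ in a cube of side $\rho\le1$ depend only on those of $\cP^2\psi$ in $\lessapprox\rho^{-1}$ cubes of side $\rho$ along a bicharacteristic. Each of the latter cubes occurs $\lessapprox1$ times. H\"older's inequality costs $\rho^{1-r}$, which is exactly the ratio of the weights in \eqref{norm} for $m=d$ and $m=d-1$. Thus $\sup_t[\cP\psi(t)]\lessapprox[\cP^2\psi]$.

A second use of Duhamel's formula, with \eqref{local}, gives $\|\psi\|_p\lessapprox h^{-\alpha-\epsilon}[\cP^2\psi]$. Summing over $\Psi$ and $h$, we get $\|T\|_{p\to p}\lesssim\eps^{-\alpha-C\epsilon}$.
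\end{proof}

\section{Proof of Theorem \ref{thm3}}

We prove \eqref{goal3}; the lower bound is Proposition \ref{lower}. Until the last subsection we take $h=1$ and
$$H=y\mu+\tfrac12\eta^2+V(y,\eta),$$
where $V$ has bounded derivatives of orders $\ge2$. We say that $V\to0$ if each of these derivatives tends to zero uniformly.

Write $X=(X_0,\dots,X_3)=(\theta,y,\eta,-\mu)$. If $|\nabla^2V|\le\beta$, the difference $\Delta$ of two trajectories satisfies
\begin{equation}\label{taylor}
\Delta_j(t)=\sum_{i\ge j}\frac{(t-t')^{i-j}}{(i-j)!}\Delta_i(t')+O(\beta|\Delta(t')|),\qquad t,t'\in[0,1].
\end{equation}

Let $\Lambda_\tau=\operatorname{diag}(\tau^{3/2},\tau^{1/2},\tau^{-1/2},\tau^{-3/2})$. If $\psi=\sum c_w\psi_w$ and $I\subset[0,1)$ is a dyadic interval of length $\tau$, then
$$\psi_I(t,\theta,y)=\tau\,\psi(t_I+\tau t,\tau^{3/2}\theta,\tau^{1/2}y)$$
has the same $L^2$ norm as $\psi$ and solves the equation with $V_\tau=\tau V\circ\Lambda_\tau$ in place of $V$. Let $c^I$ be the frame coefficients of $\psi_I(0)$, and put
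$$U_\tau c=\tau^{2\gamma}(c^I)_{|I|=\tau}.$$
For such families, $[\,\cdot\,]^p$ includes a sum over $I$. Applying the construction to each member, we have $U_{\tau\tau'}=U_{\tau'}U_\tau$.

For the time being the small parameter is called $\omega$. The notation $X\lessapprox Y$ means that for every $\epsilon>0$ we have $X\le\omega^{-\epsilon}Y$ once $\omega$ is small and $V$ is small in terms of $\omega$. The main estimate is the following.

\begin{proposition}\label{main}
If $p\ge5/2$, then $[U_\omega c]\lessapprox[c]$.
\end{proposition}

We prove it after three lemmas.

\subsubsection*{Entropy profiles}
For $a\in\RR^4$, call the numbers $a_j-a_{j+1}$ its \emph{gaps}. Let $\Sigma$ be the set of $z=(a,\sigma)\in\RR^4\times[0,1]$ whose gaps are at most $\sigma$. It is ordered coordinatewise.

Consider a sequence $\omega\to0$ with $\beta=O(\omega^\infty)$, and finitely valued random pairs $(X,t)$, where $X$ is a trajectory and $t\in[0,1)$. Logarithms and entropies $\HH$ are taken in base $1/\omega$. Let $t_\sigma$ be the left endpoint of the dyadic interval of length about $\omega^\sigma$ that contains $t$. For $z\in\Sigma$, the \emph{cell} $C(z)$ consists of $t_\sigma$ and the dyadic box with sides about $\omega^{a_j}$ that contains $X(t_\sigma)$.

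By \eqref{taylor}, the condition $|\Delta_j|\lesssim\omega^{a_j}$ for all $j$ persists for a time $\omega^\sigma$. Hence, up to $O(1)$ choices, $C(z')$ determines $C(z)$ if $z\le z'$, and $C(z)$ and $C(z')$ together determine $C(z\vee z')$.

Conditioning on an event $\Omega$ has the following effect. For any random variable $Y$, the function $\log\PP(Y|\Omega)-\log\PP(Y)$ is at most $|\log\PP(\Omega)|$ and has nonnegative mean on $\Omega$. Therefore
\begin{equation}\label{cond}
\mathbb E\bigl(|\log\PP(Y|\Omega)-\log\PP(Y)|\bigm|\Omega\bigr)\le2|\log\PP(\Omega)| .
\end{equation}
By pigeonholing and a diagonal argument, we may pass to a subsequence and condition on events with $\log\PP(\Omega)\to0$, so that $\log\PP(C(0))-\log\PP(C(z))$ tends in mean to a constant $G(z)$ for every rational $z$. Then
$$G(z')-G(z)=\lim\HH(C(z')\mid C(z))\qquad(z\le z').$$
The function $G$ extends continuously to $\Sigma$ and has the following properties.

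\begin{itemize}
\item[(P1)] $G(0)=0$, and $0\le G(z')-G(z)\le|z'-z|_1$ if $z\le z'$.
\item[(P2)] $G(z\vee z')+G(z\wedge z')\le G(z)+G(z')$ if $z\wedge z'\in\Sigma$.
\item[(P3)] Let $0<e'<e\le1-\sigma$. Suppose that $a_j-a_{j+1}=\sigma$ and that the other gaps are at most $\sigma-e$. Put $z_1=z+e(\ee_j+\ee_{j+1})$, $z_2=z+e(\ee_j+\ee_\sigma)$ and $z_3=z_1\vee z_2$. If $G(z_2+e'\ee_{j+1})>G(z_2)$, then
$$G(z_2)-G(z)\ge2(G(z_3)-G(z_1))-e'.$$
If $G(z_1+e'\ee_\sigma)>G(z_1)$, the same holds with $z_1$ and $z_2$ exchanged.
\end{itemize}

The first two are basic properties of entropy. To prove (P3), condition throughout on $C(z)$. By \eqref{taylor}, two trajectories in this cell satisfy
$$\Delta_j(t)=\Delta_j(t_\sigma)+(t-t_\sigma)\Delta_{j+1}(t_\sigma)+O(\omega^{a_j+e}),$$
and $\Delta_{j+1}$ is constant up to $O(\omega^{a_{j+1}+e})$. Thus $C_1=C(z_1)$ describes a line in a plane and $C_2=C(z_2)$ a point on it, both to relative precision $\omega^e$.

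Take two samples that are conditionally independent given $C_2$. Under the first hypothesis, with probability tending to one, their lines $C_1,C_1'$ meet at an angle $\gtrsim\omega^{e'}$. They then leave $O(\omega^{-e'})$ choices for $C_2$. Hence
$$\HH(C_2)+2\HH(C_1|C_2)=\HH(C_1,C_1',C_2)\le2\HH(C_1)+e'+o(1),$$
that is, $\HH(C_2)\ge2\HH(C_2|C_1)-e'-o(1)$. For the second assertion take samples independent given $C_1$, and use that two points at distance $\gtrsim\omega^{e'}$ leave $O(\omega^{-e'})$ choices for the line.

We call any function with (P1)--(P3) a \emph{profile}. Profiles form a compact set under locally uniform convergence. If all gaps of $z_0$ equal $\sigma_0$ and $0<e\le1-\sigma_0$, then the \emph{rescaling} $e^{-1}(G(z_0+ez)-G(z_0))$ is again a profile. We write $\one=(1,1,1,1)$.

\begin{lemma}\label{profile}
Let $G$ be a profile and $0\le s\le1$, and suppose that $G(a,\sigma)-s\sigma$ is nondecreasing in $\sigma$. If $0\le a_0-a_1\le a_1-a_2\le a_2-a_3=\sigma$, then
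$$G(a,\sigma)\ge s\sigma+s(a_0+a_1)+(1-s)(a_2+a_3)+\min_{a_3\le b\le a_0}\bigl(G(b\one,0)-2b\bigr).$$
\end{lemma}

\begin{proof}
For $s=0$, take $b=a_2$ and use (P1). Let $s>0$, put $s_*=\max\{s,\frac12\}$, and define
$$u(a,\sigma)=G(a,\sigma)-s\sigma-s_*(a_0+a_1)-(1-s_*)(a_2+a_3).$$
It suffices to show that $u(a,\sigma)\ge\min_bu(b\one,0)$. By continuity we may assume $\sigma<1$.

Given a \emph{block} of indices $\{i,\dots,m\}$, freeze the other $a_j$. Let $\Pi$ be the two-dimensional plane on which the gaps inside the block equal $\sigma$. We work where $0<\sigma<1$ and all other gaps are less than $\sigma$.

\emph{Step 1: derivatives on $\Pi$.} Let $i<m$. Single out one free variable $x$, write points as $(x,q)$, and suppose that $\Pi$ contains a direction $(0,v)$ with all components of $v$ positive. For almost every $x$, the derivative $g(x,q)=\partial_xG(x,q)$ exists at all interior points of the domain with $q$ rational. By (P2) it is nonincreasing in $q$. For $(x,q_0)\in\Pi$ put
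$$g^-(x,q_0)=\sup_{q>q_0}g(x,q),\qquad g^+(x,q_0)=\inf_{q<q_0}g(x,q),$$
with strict inequality in each coordinate. For $e>0$ there is an admissible $q$ between $q_0$ and $q_0+ev$, so
$$g^+(x,q_0+ev)\le g^-(x,q_0)\le g^+(x,q_0).$$
Hence $g^-=g^+$ at all but countably many points of almost every line in the direction $v$, and the common value is nonincreasing along the line. At such a point, (P2) traps the nearby increments of $G$ in $x$ between those at a fixed $q$ below and a fixed $q$ above. So every blow-up of $G$ at that point has the constant $x$-derivative $g^\pm$.

This applies to $x=\sigma$, with $v_j=1$. It also applies to $x=a_m$, with
\begin{equation}\label{v}
v_j=m-j,\qquad v_\sigma=1 .
\end{equation}
Call the resulting derivatives $d_\sigma\ge s$ and $d_m$. At almost every point of $\Pi$ the restriction $G|_\Pi$ is differentiable as well. A blow-up there has the form $d_\sigma\sigma+\hat G(a)$, where $\hat G$ satisfies (P2) on all of $\RR^{m-i+1}$ and is linear on the plane of arithmetic progressions.

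We can now apply the same argument to $\hat G$, with $x=a_i$ and $v_j=j-i$, and blow up again. The plane and the vectors $\ee_i,\ee_m$ span the whole space, because the block has at most four elements. So the second blow-up is a linear function $d_\sigma\sigma+\sum d_ja_j$. It agrees on $\Pi$ with the differential of $G|_\Pi$, and it inherits (P3). For a linear function with $d_\sigma\ge s>0$, (P3) says that
\begin{equation}\label{slopes}
d_j\ge d_{j+1},\qquad d_{j+1}>0\ \Longrightarrow\ d_j\ge s\qquad(i\le j<m).
\end{equation}

\emph{Step 2: descent.} We claim that for $z=(a,\sigma)\in\Pi$ and all small $e>0$ there is $z'=(a',\sigma-e)\in\Pi$ with
$$a_i'\le a_i,\qquad a_m'\ge a_m,\qquad u(z')\le u(z).$$
If $i=m$, take $a'=a$. If $s\le\frac12$, the first part of \eqref{slopes} shows that $u$ is nondecreasing on $\Pi$ in the direction with components $\frac{i+m}2-j$ and $\sigma$-component $1$. This proves the claim in that case.

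Let $s>\frac12$, and use induction on the length of the block. Minimize $u$ on the triangle in $\Pi$ given by $a_i'\le a_i$, $a_m'\ge a_m$ and $\sigma'\ge\sigma-e$. Let $z^*$ be a minimizer with least $\sigma^*$, and suppose that $\sigma^*>\sigma-e$.

Assume first that $d_m>0$ on a set of positive measure in every neighbourhood of $z^*$. Starting from almost any such point, move in the direction $-v$ of \eqref{v}. Then $d_m$ stays positive, so $d_j\ge s$ for $j<m$ by \eqref{slopes}, and $u$ does not increase. In the limit we find a minimizer on the base of the triangle, a contradiction.

Otherwise $d_m=0$ almost everywhere near $z^*$. Then $g(\cdot,q)$ vanishes almost everywhere near $a_m^*$, for some rational $q$ slightly below $z^*$. By (P1) and (P2), $G$ does not depend on $a_m$ near $z^*$. Increase $a_m^*$ slightly, and apply the induction hypothesis to the block $\{i,\dots,m-1\}$ with a much smaller step. Then reset $a_m$ so as to return to $\Pi$. The final value of $a_m$ exceeds $a_m^*$, and $u$ is nonincreasing in $a_m$ here. We have again found a minimizer in the triangle with smaller $\sigma$. The claim follows.

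\emph{Step 3.} Minimize $u$ over the points $(a',\sigma')$ that satisfy the gap condition of the lemma, with $\sigma'\le\sigma$ and $a'\in[a_3,a_0]^4$. Take a minimizer with least $\sigma'$. If $\sigma'>0$, its largest gaps form a block $\{i,\dots,3\}$, and Step 2 produces a minimizer with smaller $\sigma'$. So $\sigma'=0$ and $a'=b\one$.
\end{proof}

\subsubsection*{Two incidence estimates}
The first estimate ignores interference between wave packets.

\begin{lemma}\label{kakeya}
Let $r\ge5/4$, and let $\nu$ be a finite discrete measure on a family of curves satisfying \eqref{taylor}. Then
$$\sum_{t\in\omega\ZZ\cap[0,1)}\sum_Q\nu\{X(t)\in Q\}^r\lessapprox\max_{0\le b\le3}\omega^{(r-1)(1-2b)}\sum_B\nu\{X(0)\in B\}^r .$$
Here $Q$ runs over the dyadic boxes with sides $\omega^3,\omega^2,\omega,1$, and $B$ over the dyadic cubes of side about $\omega^b$.
\end{lemma}

\begin{proof}
Suppose this fails, by a fixed power of $\omega$, along a sequence with $\omega\to0$ and $\beta=O(\omega^\infty)$. We may take $\nu$ to be the counting measure on a finite list of labelled curves. Call the left side $Z$ and the last sum $Z_b$, and put $z=((3,2,1,0),1)$.

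Give $(X,t)$ the probability $|C(z)|^{r-1}/Z$, where $|C(z)|$ is the number of curves in its cell. Then $(r-1)\log\PP(C(z))-r\log\PP(X,t)=\log Z$ identically. Pass to a profile $G$. By \eqref{cond} and by Jensen's inequality, respectively,
\begin{align*}
\log Z&=r\HH(X,t)-(r-1)\HH(C(z))+o(1),\\
\log Z_b&\ge r\HH(X)-(r-1)\HH(C(b\one,0)).
\end{align*}
Along a subsequence, $\sS(\sigma)=\lim\HH(t_\sigma|X)$ exists. It is $1$-Lipschitz, and $G(a,\sigma)-\sS(\sigma)$ is nondecreasing in $\sigma$.

Let $F(\sigma)$ be the minimum of $G(a,\sigma)-a_0-a_1$ over the $a\in[0,3]^4$ with all gaps equal to $\sigma$. This is a Lipschitz function. Suppose that $F$ and $\sS$ are differentiable at $\sigma$, and let $s=\sS'(\sigma)$. Write a minimizer for $F(\sigma+e)$ as $z_0+ez$, rescale $G$ at $z_0$, and let $e\to0$. Lemma \ref{profile}, applied to a limit, gives
$$F'(\sigma)\ge s+5s+(1-s)-5=5s-4 .$$
Integrating, we find $b\in[0,3]$ with $G(z)-G(b\one,0)\ge1-2b+5\sS(1)$. Therefore
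$$\log Z-\log Z_b\le(5-4r)\sS(1)-(r-1)(1-2b)+o(1),$$
a contradiction.
\end{proof}

To an index $Q=(I,w)$ we attach the trajectory $X^Q$ with $X^Q(t_I)=\Lambda_{|I|}w$. For $\tau'\le\tau$, let $\mathcal B(\tau,\tau')$ be the centred box with sides $\tau^{3/2},\tau^{1/2},\tau'^{-1/2},\tau'^{-3/2}$. The entry of $\lambda^{-2\gamma}U_\lambda$ from $Q=(I,w)$ to $Q'=(I',w')$, where $I'\subset I$, is
\begin{equation}\label{entry}
O(\lambda(1+k)^{-M})\quad\text{if}\quad(X^{Q'}-X^Q)(t_{I'})\notin k\,\mathcal B(|I|,|I'|),
\end{equation}
and it is always $O(\lambda)$. Indeed, by Lemma \ref{packets} it is the inner product of a unit wave packet with a normalized packet of spatial size $\lambda^{3/2}\times\lambda^{1/2}$. One estimates this product in space and in frequency.

In particular $[U_\omega c]\lesssim\omega^{-C}[c]$ for $V$ in a bounded set. For $p\ge5/2$ we also have
\begin{equation}\label{classical}
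[U_\omega c]\lessapprox[c]+\omega^{-C}\|c\|_{\ell^p}.
\end{equation}
To see this, note that the cubes of side $\rho<\omega^{-2}$ contribute at most the last term, by \eqref{entry}. If $\rho\ge\omega^{-2}$, then $\Lambda_\omega B$ contains a translate of $\rho^{1/4}\mathcal B(1,\omega)$. Use the $\ell^2$ bound for the nearby $w$ and \eqref{entry} for the others. This bounds $\|c^I\|_B^2$ by the sum of the $|c_w|^2$ with $X_w(t_I)\in\Lambda_\omega B$, plus rapidly decreasing multiples of the same sums for the translates of that box. Now apply Lemma \ref{kakeya}, dilated by $\rho\omega^{-3/2}$, to the weights $|c_w|^2$. It bounds the terms of $[U_\omega c]^p$ of side $\rho$ by those of $[c]^p$ with sides between $\rho\omega^{3/2}$ and $\rho\omega^{-3/2}$. Summing in $\rho$ gives \eqref{classical}.

The second estimate allows interference, but only among sparse sets of packets. Call a set of indices $(I,w)$ \emph{$K$-sparse} if, for each $I$, it has at most $K\rho^2$ points in every dyadic cube of side $\rho\ge1$.

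\begin{lemma}\label{sparse}
Let $p\ge5/2$ and $\epsilon>0$. There is $N$ with the following property. Let $\omega=\lambda^N$ be small, and let $V$ be small in terms of $\omega$. Let $\WW_i$ be $\lambda^{-1}$-sparse sets of indices with $|I|=\lambda^i$. Then
$$\cT=U_\lambda1_{\WW_{N-1}}\cdots U_\lambda1_{\WW_0}$$
has norm at most $\omega^{-\epsilon}$ on $\ell^p$.
\end{lemma}

\begin{proof}
Suppose not. Take counterexamples with $N=2^k\to\infty$, with $\omega$ as small as we please in terms of $N$, and with $V$ as small as we please in terms of $\omega$.

\emph{Step 1: paths.} Discard the entries \eqref{entry} with $k\ge\omega^{-1/N^2}$; the error is $O(\omega^\infty)$. What remains of $\cT$ is a sum over paths $Q_0,\dots,Q_N$, where $Q_i=(I_i,w_i)$. By \eqref{taylor}, the box $\mathcal B(\tau,\tau')$ is stable for a time $\tau'$. Adding up the steps of a path, we get
\begin{equation}\label{chain}
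X^{Q_j}-X^{Q_i}\in CN\omega^{-1/N^2}\mathcal B(\lambda^i,\lambda^j)\quad\text{on }I_j\qquad(i<j).
\end{equation}
For $i<l<j$, this locates the position of $Q_l$ from $Q_j$, and its frequency from $Q_i$. Thus $Q_i$ and $Q_j$ determine the whole path between them up to $\omega^{-o(1)}$ choices. Also, paths whose starting points are more than $\omega^{-3}$ apart have different ends. So we may confine $w_0$ to one cube of that side, and there are then at most $\omega^{-C}$ paths.

\emph{Step 2: regularization.} Consider the families $\Gamma$ of paths obtained by restricting each $Q_i$ and each pair $(Q_i,I_{i+1})$ to some set, and the corresponding operators $\cT_\Gamma$. Choose $\Gamma$ to maximize $\|\cT_\Gamma\|/|\Gamma|^{1/N}$. Then $\|\cT\|\lesssim\omega^{-C/N}\|\cT_\Gamma\|$. The uniform distribution on $\Gamma$ is a Markov chain.

Let $b(Q_i)$ be the number of initial segments that end at $Q_i$. Split $\Gamma$ into $J\le(C\ln(1/\omega))^{3N+2}$ classes according to the dyadic sizes of all the numbers $b(Q_i)$, $\PP(Q_i)$ and $\PP(Q_i,I_{i+1})$. Some class $\Omega$ has $\|\cT_\Omega\|\ge\|\cT_\Gamma\|/J$. By maximality, $\PP(\Omega)\ge J^{-N}$. There are numbers $n_i$ and $m_i$ such that, on $\Omega$,
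$$\PP(I_{i+1}|Q_i)\sim1/n_i,\qquad\PP(Q_i|Q_{i+1})=b(Q_i)/b(Q_{i+1})\sim1/m_i .$$
Within $\Omega$, each $Q_i$ is therefore followed by $O(n_i)$ intervals, and each $Q_{i+1}$ has $O(m_i)$ predecessors. Apart from the factor $\lambda^{2\gamma}$, the $i$th step of $\cT_\Omega$ has norm $O(\sqrt{n_i})$ on $\ell^2$ and $O(\lambda m_i)$ on $\ell^\infty$. By interpolation,
\begin{equation}\label{RT}
\log\|\cT\|^p\le\sum_i\log n_i+(p-2)\Bigl(\sum_i\log m_i-2\Bigr)+o(1).
\end{equation}

\emph{Step 3: limits.} For dyadic rational $\sigma$, write $Q^\sigma=Q_{N\sigma}$, and let $t=t_{I_N}$. Condition on $\Omega$, and then further, so that every $(X^{Q^\sigma},t)$ has a profile $G^\sigma$. By our choice of $\omega$, the error in \eqref{cond} can be kept $o(1/N)$. Along a subsequence, define
$$\sS(\sigma)=\lim\sum_{i<N\sigma}\log n_i,\qquad\sL(\sigma)=\lim\sum_{i<N\sigma}\log m_i,$$
and $\sS_\sigma(\sigma')=\lim\HH(t_{\sigma'}|Q^\sigma)$ for $\sigma'\ge\sigma$. The Markov property and Step 1 give
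\begin{equation}\label{L}
\sL(\sigma')-\sL(\sigma)=\lim\HH(Q^\sigma|Q^{\sigma'}).
\end{equation}
All these functions extend to Lipschitz functions. The Markov property also shows that $\HH(I_{l+1}|I_l,Q_i)$ is nonincreasing in $i\le l$, up to $o(1/N)$. Hence $\sS'\le\sS_{\sigma'}'\le\sS_\sigma'$ almost everywhere on $[\sigma',1]$ if $\sigma\le\sigma'$. Put
$$s(\sigma_0)=\inf_{\sigma<\sigma_0}\sS_\sigma'(\sigma_0)\ge\sS'(\sigma_0).$$

Let $\sigma_0$ be an irrational Lebesgue point of $s$, of $\sL'$, and of all $\sS_\sigma'$ with $\sigma<\sigma_0$. Let dyadic intervals $[\sigma,\sigma+e]$ shrink to $\sigma_0$. For each fixed $\sigma_1<\sigma_0$ we eventually have $s\le\sS_\sigma'\le\sS_{\sigma_1}'$ on them. So the mean of $|\sS_\sigma'-s_0|$ over these intervals tends to zero, where $s_0=s(\sigma_0)$.

Rescale $G^\sigma$ by $e$ at the point $(\sigma(\frac32,\frac12,-\frac12,-\frac32),\sigma)$, whose cell is $Q^\sigma$, and let $G$ be a limit. Then $G$ satisfies the hypothesis of Lemma \ref{profile} with $s_0$, and $G(0,1)=s_0$. Sparseness gives $G(b\one,0)\ge2b$ for $b\le0$. Let $a=(0,0,-\frac12,-\frac32)$. By \eqref{chain}, $Q^{\sigma+e}$ determines the cell corresponding to $(a,1)$ up to $\omega^{-o(1)}$ choices. So \eqref{L} and Lemma \ref{profile} give
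$$\sL'(\sigma_0)\le G(0,1)-G(a,1)\le2(1-s_0).$$
Thus $\sL(1)\le2-2\sS(1)$. The limit of the right side of \eqref{RT} is then at most $(5-2p)\sS(1)\le0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $\mathcal D(\omega)$ be the upper limit, as $V\to0$, of the norm of $U_\omega$ for $[\,\cdot\,]$. It is submultiplicative and $O(\omega^{-C})$. If the proposition fails, then $\mathcal D(\omega)=\omega^{-\vartheta+o(1)}$ with $\vartheta>0$. Take $N$ from Lemma \ref{sparse} with $\epsilon=\vartheta/2$, and let $\omega=\lambda^N$.

Let $c^0=c$ with $[c]=1$. Given $c^i$, let $\WW_i$ consist of the indices $(I,w)$ with
$$0<\|c^i_I\|_B^2\le\lambda^{-1}\rho_B^2|c^i_{I,w}|^2\quad\text{for all dyadic cubes }B\ni w.$$
This set is $\lambda^{-1}$-sparse. Let $b^i$ be the part of $c^i$ outside $\WW_i$, and put $c^{i+1}=U_\lambda(c^i-b^i)$. Then $[b^i]\le[c^i]\lessapprox\lambda^{-i\vartheta}$. The definition of $\WW_i$ and Lemma \ref{sparse} give
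$$\|b^i\|_{\ell^p}^p\le\sum_{I,B}\|c_I^i\|_B^2\bigl(\lambda\rho_B^{-2}\|c_I^i\|_B^2\bigr)^{r-1}=\lambda^{r-1}[c^i]^p,\qquad\|c^N\|_{\ell^p}\le\omega^{-\vartheta/2}.$$
If $\omega'$ is a sufficiently small fixed power of $\omega$, then \eqref{classical} gives $[U_{\omega'}b^i]\lessapprox\lambda^{-i\vartheta}$ and $[U_{\omega'}c^N]\lessapprox\omega^{-\vartheta}$. Since
$$U_{\omega\omega'}c=U_{\omega'}c^N+\sum_{i<N}U_{\lambda^{N-i}}U_{\omega'}b^i,$$
we get $\mathcal D(\omega\omega')\lessapprox\omega^{-\vartheta}$. This contradicts $\vartheta>0$.
\end{proof}

\subsubsection*{End of the proof}
We return to the parameter $h$ and prove \eqref{local} in the class (B). Dilation by $\sqrt h$ changes both sides by the same factor. It brings us to the setting above, with $|w|\lesssim h^{-1/2}$ and
$$V_\tau=a\tau^2y^2+P^2\varrho(\tau y/P,\eta/P),\qquad P=(\tau/h)^{1/2}.$$
This is as small as we wish for $Ch\le\tau\le1/C$, if $\beta$ is small and $C$ is large. Iterate Proposition \ref{main} with a fixed small $\omega$. For any $\epsilon>0$ and small enough $\beta$, we obtain
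\begin{equation}\label{iter}
\tau^{p-2}\sum_{|I|=\tau}[c^I]^p\lesssim h^{-\epsilon}[c]^p\qquad(h\le\tau\le1,\ p\ge5/2).
\end{equation}

\emph{The case $p=5/2$.} Take $\tau\sim h$. The frequencies of $\psi_I$ are then $\lessapprox1$, so
$$\|\psi\|_{L^p(I\times\RR^2)}^p=\tau^{3-p}\|\psi_I\|_{L^p([0,1]\times\RR^2)}^p\lessapprox\tau^{3-p}[c^I]^p .$$
Since $3-p=p-2$, \eqref{iter} gives \eqref{local} with $\alpha=0$.

\emph{The case $p=4$.} Fix a large $C_0$ and a smooth partition of unity in $\eta$ at scale $C_0h^{-1/6}$. For a dyadic union $J$ of its intervals, of length $C_0h^{-1/2}\tau$ with $h^{1/3}\le\tau\le1$, let $\sP_J$ be the sum of the corresponding multipliers. A Whitney decomposition of $\psi^2$ and orthogonality in $y$ give
$$\|\psi\|_4^4\lessapprox\sum_\tau\sum_{J\sim J'}\|\sP_J\psi\,\sP_{J'}\psi\|_2^2 .$$
The distance between $J$ and $J'$ is comparable to their length, except that it may be smaller for the least $\tau$.

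Rescale to an interval $I$ of length $\tau$, and put $\rho=(\tau^3/h)^{1/2}\le P$. Then $|J|=C_0\rho$, while $|\mu|\lesssim\rho$ and $|\dot\eta|\lesssim\rho$ on the relevant trajectories. We claim that
\begin{equation}\label{bil}
\sum_{J\sim J'}\int_0^1\|\sP_J\psi_I\,\sP_{J'}\psi_I\|_2^2\,dt\lessapprox\sum_{\rho_B\sim\rho}\|c^I\|_B^4\lesssim\rho^2[c^I]^4 .
\end{equation}
Undoing the scaling multiplies the left side by $\tau^{-1}$, and $\tau^{-1}\rho^2=h^{-1}\tau^2$. So \eqref{iter} will give \eqref{local} with $\alpha=\frac14$.

If $\rho$ is below a small power of $1/h$, the claim follows from Bernstein's inequality. Otherwise split $\psi_I=\sum\psi_B$ according to the cubes $B$ of side about $\rho$. The kernel of $\sP_J$ has $L^1$ norm $\lessapprox1$ and decays rapidly at unit scale. By Lemma \ref{packets}, only pairs $B,B'$ at distance $O(\rho)$ with frequencies near $J,J'$ matter, and for fixed $J$ their contributions have bounded overlap. Their $y$-velocities differ by $\sim C_0\rho$.

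Let $v_\mu$ and $v'_{\mu'}$ be the Fourier transforms of $\psi_B$ and $\psi_{B'}$ in $\theta$. Bernstein's inequality in $\theta$ costs a factor $\rho$. It remains to show that, uniformly in $y_0$ and up to negligible errors,
\begin{equation}\label{trace}
\int_0^1\!\!\int|v_\mu(t,y)\,v'_{\mu'}(t,y+y_0)|^2\,dy\,dt\lesssim\rho^{-1}\|v_\mu(0)\|_2^2\,\|v'_{\mu'}(0)\|_2^2 .
\end{equation}
Centre both equations on the same trajectory from $B$, and measure $y$ in units $\rho$. The product $v_\mu(t,y)v'_{\mu'}(t,y')$ then solves a semiclassical equation with parameter $\rho^{-2}$ and a uniformly smooth real symbol. It is microlocalized in a bounded set on which the Hamilton field is transversal to the hypersurfaces $y'-y=\text{const}$. Factor the symbol and use the energy estimate with $y'-y$ as the time variable (see \cite[Chapter 7]{Z}). This bounds the $L^2$ norm on each such hypersurface by the $L^2$ norm of the data. Scaling back gives \eqref{trace}.

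Proposition \ref{reduction} now yields \eqref{goal3}. \qed

\section{Proof of Theorem \ref{thmn}}

We prove \eqref{goala} and \eqref{goalb}; the lower bounds are in Proposition \ref{lower}. Let $k=d-2$.

\subsubsection*{Refined decoupling}
The theorem of Bourgain and Demeter \cite{BD} states the following. If the $F_j$ have spectra in boundedly overlapping $K^{-1}$-caps of the $K^{-2}$-neighbourhood of a compact elliptic paraboloid in $\RR^{k+1}$, then $\|\sum F_j\|_p\le C_\epsilon K^\epsilon(\sum\|F_j\|_p^2)^{1/2}$ for $2\le p\le2+4/k$. We need a refined form with one degenerate direction. For weighted formulations of this kind, compare \cite{CLPY}.

\begin{lemma}\label{dec}
Let $H$ belong to {\rm(A)}, and let $\psi=\sum c_w\psi_w$ solve the equation with the Hamiltonian \eqref{HI}, where $|\xi_w|\lesssim P$. For a large $M$ put $\fm=\sum|c_w|^2(1+|x-x_w(t)|)^{-M}$. If $2\le p\le2+4/k$, then
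$$\int_0^1\!\!\int|\psi|^p\,\fm^{1-r}\le C_\epsilon P^{r-1+\epsilon}\|c\|_2^2 .$$
\end{lemma}

\begin{proof}
Let $K=P^\epsilon$, and let $\psi_B$ and $\fm_B$ be the sums over $w\in B$. We claim that if $B$ has side $\rho$, with $K^{10}\le\rho\le P/K^2$, and $B'$ runs over its subcubes of side $\rho/K$, then
\begin{equation}\label{step}
\iint|\psi_B|^p\fm_B^{1-r}\lesssim K^{r-1+\epsilon}\sum_{B'}\iint|\psi_{B'}|^p\fm_{B'}^{1-r}+\|c\|_B^2 .
\end{equation}
The lemma follows by iteration. Indeed, only $K^C$ cubes of side $P/K^2$ matter at any point, and $|\psi_B|^2\lesssim K^C\fm_B$ when $\rho\le K^{10}$.

To prove the claim, centre the equation on a trajectory from $B$. Then $|X_w|\lesssim\rho$, and the Hamiltonian is a quadratic form in $X$ up to $O(\rho^3/P)=O(\rho^2/K^2)$. The amplitudes $a_w$ have bounded time derivatives, by the equation they satisfy.

Take a box with centre $(t_0,x_0)$, of length $(K/\rho)^2$ in time and $K/\rho$ in space. Let $\chi$ be an adapted Schwartz cutoff with compact spectrum. Only packets with $|x_w(t_0)-x_0|\le K$ matter. For these, on the $K$-fold dilate of the box,
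$$\nabla_{t,x}\Theta_w=\bigl(-H(t_0,x_0,\xi_w(t_0))+O(K\rho),\ \xi_w(t_0)+O(1)\bigr),$$
and $\psi_w$ is a plane wave times a slowly varying factor. So, up to negligible errors, $\chi\psi_{B'}$ has spectrum in a $\rho/K$-cap of the $O(\rho^2/K^2)$-neighbourhood of a fixed quadric. These caps overlap boundedly, because the flow is bi-Lipschitz.

Complete the square in $\eta$. Decoupling trivially in $\mu$ costs $K^\gamma$, and each resulting piece lies near a cylinder over an elliptic paraboloid. By \cite{BD} and H\"older's inequality,
\begin{align*}
\|\chi\psi_B\|_p^p&\lesssim K^{r-1+\epsilon}\Bigl(\sum\|\chi\psi_{B'}\|_p^2\Bigr)^r\\
&\le K^{r-1+\epsilon}\,\fm_B(t_0,x_0)^{r-1}\sum\fm_{B'}(t_0,x_0)^{1-r}\|\chi\psi_{B'}\|_p^p .
\end{align*}
The weights are essentially constant on the dilated box. Summing over the boxes gives \eqref{step}.
\end{proof}

\subsubsection*{Proof of \eqref{goala}}
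Here $r-1=4/(3k)$. By Proposition \ref{reduction}, we must prove $\|\psi\|_p^p\lessapprox h^{1-(k+1)(r-1)}[c]^p$ in the class (A).

On an interval $I$ of length $\tau$, use the packets associated with \eqref{HI}, indexed by their centres in the original phase space. Let $[c]_\tau$ be the sum \eqref{norm} restricted to $\rho_B\ge1/P$. Let $\mathcal C(\tau)$ be the best constant in
$$\|\psi\|^p_{L^p(I\times\RR^{d-1})}\le\mathcal C(\tau)[c]_\tau^p .$$
By the transport principle, re-expanding $\psi$ on a subinterval increases this norm by a factor $\lessapprox1$. So it is enough to consider small $\tau$.

Put $K=h^{-\epsilon}$. If $\tau\le K^Ch$, Bernstein's inequality gives $\mathcal C(\tau)\lesssim K^{C'}h^{1-(k+1)(r-1)}$. It therefore suffices to prove, and to iterate $O(1/\epsilon)$ times, the inequality
\begin{equation}\label{rec}
\mathcal C(\tau)\lessapprox\mathcal C(\tau/K)+K^Ch^{1-(k+1)(r-1)} .
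\end{equation}

Let $[c]_\tau=1$. Discard the negligible coefficients, and sort the others by the dyadic size $\fd$ of $\max_{B\ni w}\rho_B^{-k-1}\|c\|_B^2$. We may keep a single class, for which
\begin{equation}\label{frost}
\|c\|_B^2\lesssim\fd\rho_B^{k+1},\qquad\|c\|_2^2\lesssim\fd,\qquad\fd^{r-1}\|c\|_2^2\lesssim1 .
\end{equation}
Divide space-time into cubes of side $\tau/P$. By pigeonholing, it suffices to estimate $\psi$ on a family $\mathcal X$ of cubes on which it has comparable $L^p$ norms, or on any half of that family.

The \emph{tube} of $w$ is the $K\tau/P$-neighbourhood of its path, and its \emph{mass} is $|c_w|^2$. Cut $I$ into $K$ equal intervals $I_j$. Let $I_{j(w)}$ be one in which the tube meets the most cubes of $\mathcal X$, and let $N_w$ be their number. On $I_j$, call $w$ \emph{near} if $|j(w)-j|\le1$, and \emph{far} otherwise. Each $w$ is near on at most three intervals, and $[\,\cdot\,]_\tau^p$ is superadditive on disjoint sets of indices. So the near packets contribute $\lessapprox\mathcal C(\tau/K)$.

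Consider two cubes at time distance at least $\tau/K$, and two tubes that meet both. Since $\partial_\eta^2H\ge\frac12$ and $\tau$ is small, Hamilton's equations give $|\Delta\eta|\lesssim K^2/P+|\Delta\mu|$. The indices of all such tubes therefore lie in $K^CP$ cubes of side $1/P$. By \eqref{frost}, their total mass is at most $\mathfrak p=K^C\fd P^{-k}$.

Fix $N_0>0$. On average over $\mathcal X$, the tubes through a cube with $N_w\le N_0$ have mass at most $KN_0\|c\|_2^2/|\mathcal X|$. For every cube, the far tubes through it with $N_w>N_0$ have mass at most $|\mathcal X|\mathfrak p/N_0$. Optimizing in $N_0$, we find that on half of $\mathcal X$ the far tubes have mass $\lesssim K^C\fd P^{-k/2}$.

Apply Lemma \ref{dec} to the far packets of each $I_j$, and undo the scaling. Since $\tau=hP^2$, their contribution is
$$\lessapprox K^C\tau\Bigl(\frac{\fd P^{-k/2}}{h(\tau/P)^k}\Bigr)^{r-1}\|c\|_2^2\lesssim K^Ch^{1-(k+1)(r-1)}P^{2-3k(r-1)/2}.$$
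The exponent of $P$ vanishes, which proves \eqref{rec}. \qed

\subsubsection*{Proof of \eqref{goalb}}
Let $p=2d/(d-1)$. The local smoothing theorem \cite{O} states that, for all $\epsilon>0$,
$$\|e^{it\sqrt{-\Delta}}f\|_{L^p([1,2]\times\RR^d)}\le C_\epsilon\|f\|_{W^{\epsilon,p}} .$$
By scaling, the same bound holds for the $L^p$ mean over any bounded interval $|t|\le\tau$. The operator $\partial_t^2+A^2$ is the conformal wave operator on $\RR\times S^d$. The Penrose map, centred at finitely many points, therefore transfers this bound to the sphere for $\tau\le2$. Since $e^{i\pi A}$ is, up to sign, the antipodal map, we obtain
\begin{equation}\label{LS}
\frac1\tau\int_{|t|\le\tau}\|e^{itA}f\|_p^p\,dt\lesssim\|f\|_{W^{\epsilon,p}}^p\qquad(\tau>0).
\end{equation}

Decompose $T$ as in Proposition \ref{reduction}, but with $h_0=(2R)^{-1/2}$. By \eqref{xi}, each of the $O(\log2R)$ pieces has the form $m(\xi_1,\mu)$. Here $m$ is a bump on the $\eps$-neighbourhood of a curve transversal to the $\xi_1$ direction. Consider the operator
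$$F\longmapsto\iint\hat m(s,\theta)(1+\eps^2s^2)\,e^{i\theta\mu}F(s)\,ds\,d\theta$$
from $L^q(\RR\times S^d)$ to $L^q(S^d)$. By Plancherel's theorem, its norm is $O(\eps^{1/2})$ for $q=2$ and $O(\eps^{-1/2})$ for $q=\infty$. So it is $O(\eps^{1/p-\gamma})$ for $q=p$. Apply it to $F(s)=(1+\eps^2s^2)^{-1}e^{is\xi_1}f$, where we may assume that $f$ has degree $O(R)$. By \eqref{LS}, $\|T\|_{p\to p}\lesssim R^{2\epsilon}\eps^{-\gamma}$.

It remains to see that we may assume $R\le\eps^{-C}$. Write $T$ as a superposition of the operators $\cos(s\sqrt E)$. By \eqref{cks}, the part with $|s|\gtrsim\eps^{-2}$ has norm $O(1)$. By finite propagation speed, the norm of the rest is comparable to its norm on functions supported in one Carnot--Carath\'eodory ball of radius $\eps^{-2}R^{-1/2}$.

Dilate by $R^{1/2}$ horizontally and by $R$ vertically. On a fixed multiple of this ball, the coefficients of $E$ then differ from those of the Heisenberg sublaplacian by $O(\eps^{-C}R^{-1/2})$. By Duhamel's formula and subellipticity, the two kernels differ by $O(\eps^{-C}R^{-c})$ for some $c>0$. Hence, once $R$ exceeds a fixed power of $1/\eps$, the quantity $1+\|T\|_{p\to p}$ is comparable to its Heisenberg analogue, which does not depend on $R$. \qed

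\section{Final remarks}

\subsubsection*{Necessary conditions}
The following bound completes the proofs of both theorems.

\begin{proposition}\label{lower}
For all $n\ge2$ and all $p$,
$$\delta_c(p)\ge\max\Bigl\{d\gamma-\frac12,\ \frac{d+2}3\gamma-\frac16\Bigr\}.$$
\end{proposition}

\begin{proof}
Let $\delta>\delta_c(p)$, and let $p'\le2$ be the dual exponent. Use the rescaling of Proposition \ref{reduction}, with $\kappa$ small and fixed and $h\to0$. For $e$ near $1$ put
$$T_e=\chi((E-e)/h)\chi_0(E),$$
where $0\ne\hat\chi\in C_c^\infty(c,2c)$, $c$ is small, and $\chi_0\in C_c^\infty(0,\infty)$ equals $1$ near $1$. Writing this multiplier as an average of Riesz multipliers against its derivative of order $\delta+1$, we get $\|T_e\|_{p'\to p'}\lessapprox h^{-\delta}$.

Take normal coordinates $(t,y)$ on the base, and the radial gauge for $\theta$. The base metric is then Euclidean up to $O(t^2+|y|^2)$. The connection form vanishes at the origin, and its $dt$-component is $O(|y|)$. Let
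$$f=e^{it/h}a(t/\tau_1,y/\tau_2,\theta/h),\qquad(\tau_1,\tau_2)=(h,h)\ \text{ or }\ (h^{1/3},h^{2/3}),$$
cut off to the chart, where $\hat a$ is supported in a small ball about $0$. The volume occupied by $f$ is $v=\tau_1\tau_2^{d-2}h$.

In both cases $\|(E-1)f\|_2\lesssim(h/\tau_1)\|f\|_2$, with a small constant in the first case. Averaging over $|e-1|\lesssim h/\tau_1$ and using the spectral theorem, we find $e$ with $\|T_ef\|_2^2\gtrsim\tau_1v$.

We also have $\|T_ef\|_\infty\lessapprox h^{(1-d)/2}\|f\|_1$. To see this, expand $f$ in the frame. Each coefficient is $O(h^{-d/4})$ times the $L^1$ norm of $f$ near $x_w$. By Lemma \ref{packets}, $|T_e\phi_w|\lesssim h^{1/2-d/4}$. Its value at a given point is negligible unless $w$ has energy within $\lessapprox\sqrt h$ of $e$ and its trajectory passes within $\lessapprox\sqrt h$ of that point, at a time of modulus between $c$ and $2c$. Horizontal lines in the Heisenberg group have no conjugate points. So for small $\kappa$ the exponential map is a diffeomorphism near the covectors in question, and for each $x_w$ there are $\lessapprox1$ such $\xi_w$. The bound follows.

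Combining these estimates gives
$$\tau_1v\lesssim\|T_ef\|_{p'}^{p'}\|T_ef\|_\infty^{2-p'}\lessapprox h^{-\delta p'}v\,\bigl(h^{(1-d)/2}v\bigr)^{2-p'} .$$
That is, $\tau_1^{1/2+\gamma}(h^{(1-d)/2}v)^{-2\gamma}\lessapprox h^{-\delta}$. The two choices of $(\tau_1,\tau_2)$ have $v=h^d$ and $v=h^{2d/3}$, and they give the two stated bounds.
\end{proof}

\subsubsection*{Results on the Heisenberg group}
The comparison at the end of Section 4 shows that all our upper bounds also hold for the Riesz means on the Heisenberg group of dimension $d$. In particular, the range $\gamma\ge3/(2d+2)$ of the Bochner--Riesz theorem in \cite{MNSS} extends to $\gamma\ge\frac14$ if $d=3$, and to $\gamma\ge2/(3d-2)$ if $d\ge5$.

\subsubsection*{What remains open}
By Proposition \ref{lower}, the formula $\delta_c(p)=d\gamma-\frac12$ fails for $\gamma<1/(2d-2)$. For $d\ge5$ we do not know whether it holds for all $\gamma\ge1/(2d-2)$, nor the exact index for smaller $\gamma$. Our arguments lose arbitrarily small powers, so they say nothing about the endpoint $\delta=\delta_c(p)$.

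\end{document}
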